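\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\e}{\varepsilon}
\newcommand{\ox}{\otimes}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Push}{\operatorname{Push}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{question}[proposition]{Question}

\title[Vanishing cycles of Donaldson's pencils]{The vanishing cycles of asymptotically holomorphic Lefschetz pencils}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\renewcommand{\theenumi}{\roman{enumi}}

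\begin{abstract}
We give a topological description of the set of vanishing cycles of Donaldson's Lefschetz pencils of large degree on a closed symplectic $4$-manifold with arbitrary fundamental group. When this group is virtually polycyclic, the description reduces to two homotopical conditions on a curve. When it is trivial, the monodromy group is a full $r$-spin mapping class group, which answers a question of Banerjee and Salter. We also prove, in all dimensions, that any two vanishing spheres are joined by a chain of vanishing spheres in which consecutive terms meet in one point.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The subject of this article is the set of all vanishing spheres of the pencils constructed by Donaldson in \cite{Do99}. Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n\geq4$, and let $L$ be a hermitian line bundle with curvature $-i\omega$. Fix a sequence of Donaldson's $\e$-transverse Lefschetz pencils, defined by sections of $L^{\ox k}$ (see Section \ref{sec:tools}). We write $W$ for the reference fiber, $\Delta$ for the set of Lagrangian isotopy classes of vanishing spheres in $W$, and $\Gamma$ for the monodromy group, which is generated by the Dehn twists $\tau_a$, $a\in\Delta$. All three depend on $k$. Our starting point is the main result of Amor\'os, Mu\~noz and Presas:

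\begin{theorem}[Theorem 1.3 in \cite{AMP}]\label{thm:AMP}
For $k$ large enough, $\Gamma$ acts transitively on $\Delta$.
\end{theorem}

Thus $\Delta$ is one orbit, and we want to know which. The answer will be phrased in terms of the following notion.

\begin{definition}
Two Lagrangian isotopy classes of spheres are adjacent if they have representatives that meet in exactly one point, transversely. A chain is a finite sequence of classes in which consecutive terms are adjacent.
\end{definition}

If $a$ and $b$ are adjacent then $\tau_a\tau_b(a)=b$. So our first result is a refinement of Theorem \ref{thm:AMP}, which is used in its proof.

\begin{theorem}\label{thm:chain}
For $k$ large enough, any two vanishing spheres are joined by a chain of vanishing spheres.
\end{theorem}

Suppose now that $\dim M=4$, so that $\Delta$ is a set of isotopy classes of simple closed curves on the surface $W$. Let $E\to M$ be the circle bundle of $\det_\C TM\ox L^{\ox(-k)}$, and let $UW$ be the circle bundle of $TW$. The adjunction isomorphism identifies $UW$ with $E|_W$, and so gives a map $\theta:UW\to E$.

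\begin{definition}
A simple closed curve in $W$ is admissible if $\theta$ maps its tangent lift to a contractible loop in $E$.
\end{definition}

In other words, the curve bounds a singular disc in $M$ over which its tangent field extends to a section of $E$. Adjacency turns the set of isotopy classes of admissible curves into a graph, which depends only on the homomorphism $\theta_*:\pi_1(UW)\to\pi_1(E)$. The main result of the article is

\begin{theorem}\label{thm:main}
Let $\dim M=4$. For $k$ large enough, $\Delta$ is a connected component of the graph of admissible curves. In particular, a curve that meets a vanishing cycle transversely in one point is a vanishing cycle if and only if it is admissible.

The component is determined as follows. There is a constant $R_0$, independent of $k$, such that every ball of radius $R_0k^{-1/2}$ in $M$ contains two admissible curves meeting transversely in one point, and any two such curves belong to $\Delta$.
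\end{theorem}

For a class of fundamental groups which includes the finite, abelian and nilpotent ones, the graph can be eliminated from the statement.

\begin{theorem}\label{thm:poly}
Let $\dim M=4$ and suppose that $\pi_1(M)$ is virtually polycyclic. For $k$ large enough, a simple closed curve $c\subset W$ is a vanishing cycle if and only if
\begin{enumerate}
\item $c$ is admissible, and
\item $W-c$ is connected and $\pi_1(W-c)\to\pi_1(M)$ is surjective.
\end{enumerate}
Hence $\Gamma$ is the group generated by the twists along all such curves.
\end{theorem}

If $M$ is simply connected then $\pi_1(E)=\Z/r$, where $r$ is the divisibility of $c_1(M)-kc_1(L)$, and $\theta_*\in H^1(UW;\Z/r)$ is an $r$-spin structure on $W$.

\begin{theorem}\label{thm:spin}
Let $M$ be simply connected of dimension $4$. For $k$ large enough, $\Gamma$ is the stabilizer of the $r$-spin structure $\theta_*$ in the mapping class group $\Mod(W)$. In particular it has finite index.
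\end{theorem}

The problem of deciding which curves are vanishing cycles was raised by Donaldson \cite{Do00}. For toric surfaces it was studied by Cr\'etois and Lang \cite{CL} and by Salter \cite{Sa}, and for complete intersections by Banerjee and Salter \cite{BS1}. The closest work to ours is \cite{BS2}, where Banerjee and Salter prove Theorem \ref{thm:spin}, and the corresponding case of Theorem \ref{thm:poly}, for simply connected \emph{projective} surfaces. They ask there whether this extends to simply connected symplectic $4$-manifolds, and Theorem \ref{thm:spin} says that it does. Their ampleness bound is explicit, whereas our bound on $k$ is not.

For projective surfaces with $\pi_1\neq1$, Banerjee showed that $\Gamma$ can have infinite index, studied its image modulo the terms of the Johnson filtration \cite{Ba1}, and proved that it acts with dense orbits on character varieties of semisimple groups \cite{Ba2}. We know of no earlier description of the vanishing cycles in that generality. On a projective surface Donaldson's construction can be carried out with holomorphic sections, so Theorems \ref{thm:main} and \ref{thm:poly} also provide one for high powers of an ample line bundle.

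The proof in \cite{BS2} degenerates the fiber to a reducible algebraic curve. We proceed differently. At the scale $k^{-1/2}$ the fiber looks like the zero set of an entire function. Replacing this function by a polynomial, we show that \emph{every} piece of $W$ of that size lies in a Milnor fiber, whose vanishing cycles are known by work of Portilla Cuadrado and Salter \cite{PS}. The passage from this local statement to the global one is purely topological. It uses the generators of framed mapping class groups found by Calderon and Salter \cite{CS2}, and a group of automorphisms of the bundle $UW$ which need not cover elements of $\Gamma$, but which still produces vanishing cycles. The idea of inserting a local model by deforming the pencil comes from \cite{AMP} and \cite{AuMP}, and Milnor fibers of plane curve singularities are also used in \cite{BS2}.

Section \ref{sec:tools} collects what we need from asymptotically holomorphic theory, and Section \ref{sec:chains} contains the proof of Theorem \ref{thm:chain}. Section \ref{sec:surfaces} is about curves on framed surfaces. The local structure of the fiber is described in Section \ref{sec:local}, and Theorems \ref{thm:main}, \ref{thm:poly} and \ref{thm:spin} are deduced from it in Section \ref{sec:proofs}. Section \ref{sec:final} gives an application and an open question.

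\section{Asymptotically holomorphic tools}\label{sec:tools}

Fix a compatible almost complex structure on $M$, with metric $g$. From now on all norms and distances refer to $g_k=kg$, and \emph{bounded} means bounded independently of $k$. Sequences may be indexed by any infinite set of integers $k$, and we usually drop the index.

\begin{definition}
A sequence of sections $s$ of $L^{\ox k}$ is asymptotically holomorphic if $|\nabla^js|=O(1)$ for $0\le j\leq3$ and $|\nabla^j\bar\partial s|=O(k^{-1/2})$ for $0\le j\leq2$. A section of a hermitian bundle is $\e$-transverse if, wherever its norm is less than $\e$, its covariant derivative has a right inverse of norm at most $\e^{-1}$.

A Donaldson pair is a pair $s=(s^1,s^2)$ of asymptotically holomorphic sequences such that $s^1$, $s^1\oplus s^2$ and $\partial(s^2/s^1)$ are $\e$-transverse where they are defined, for some $\e>0$ and all large $k$.
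\end{definition}

The following is the content of \cite{Do99}; see also \cite[Propositions 2.7 and 2.8]{AMP}, and \cite{Au} for the control of the perturbations in higher norms.

\begin{theorem}[Donaldson]\label{thm:Don}
Let $s$ be a Donaldson pair and let $\delta>0$.
\begin{enumerate}
\item For large $k$, the pair $s$ can be corrected so that $s^1/s^2$ becomes a symplectic Lefschetz pencil with distinct critical values, having $Z(s^1)$ as a regular fiber. The correction is smaller than $\delta$ in $C^1$, and also in $C^2$ at distance at least $1$ from the base locus. It can be made in $1$-parameter families, and different choices give isotopic pencils.
\item For every asymptotically holomorphic pair $u$ there is a family of Donaldson pairs $s_t$, $t\in[0,1]$, with constants independent of $t$, such that $s_0=s$ and $|s_t-(1-t)s-tu|_{C^2}<\delta$ for large $k$.
\end{enumerate}
\end{theorem}

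Away from the base locus, the correction in (i) replaces the function by its complex quadratic approximation near each critical point, which is why it is $C^2$-small. The normalization $s_0=s$ in (ii) is obtained by adding a short linear segment to the family, since estimated transversality is an open condition. We will use the same notation for a pair and its correction, absorbing the difference in $\delta$, and we refer to (ii) as \emph{deforming $s$ to $u$ with error $\delta$}. The reference fiber is $W=Z(s^1)$.

A family $W_t$ of closed symplectic submanifolds of $M$ gives, by Moser's theorem, a bijection between Lagrangian isotopy classes in $W_0$ and in $W_1$, called \emph{transport}. The two ends of a family of Lagrangian spheres $a_t\subset W_t$ correspond under it. A \emph{vanishing sphere} is the boundary of a small Lefschetz thimble, transported to $W$ along any path of regular values. In a family of pencils the critical values move by an isotopy of $\CP^1$, which carries these paths along. Therefore \emph{in any deformation as above, transport along $Z(s^1_t)$ identifies the sets of vanishing spheres.}

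Around a point $p\in M$, which may depend on $k$, we use Darboux coordinates $z\in\C^n$ for $k\omega$ that are complex linear at $p$. Let $\sigma$ be the Gaussian section of \cite{Do96} at $p$. It equals $e^{-|z|^2/4}$ in a unitary gauge and is cut off at distance of order $k^{1/6}$. For each fixed polynomial $Q$, the sequence $Q\sigma$ is asymptotically holomorphic, and it decays away from $p$ together with its derivatives, uniformly in $k$.

Let $P$ be a polynomial on $\C^n$ with $0$ as a regular value, and let $K\subset P^{-1}(0)$ be compact. If a function $f$ is $C^1$-close to $P$ near $K$, then $f^{-1}(0)$ is there a normal graph over $P^{-1}(0)$, and the restrictions of the Liouville form to the two hypersurfaces are $C^0$-close. Moser's argument thus gives a symplectic embedding $j_f$ into $f^{-1}(0)$ of a neighborhood of $K$ in $P^{-1}(0)$. It depends continuously on $f$, and it is $C^1$-close to the inclusion if $f$ is $C^2$-close to $P$.

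\begin{lemma}\label{lem:stable}
Let $a\subset P^{-1}(0)$ be the boundary of a compact Lefschetz thimble of $P$, over a path which is straight near the critical value. There exist $R,\delta>0$ with the following property. If a symplectic Lefschetz pencil is given on a Darboux ball $B(R)$ by a function $f$ with $|f-P|_{C^2}<\delta$, then $j_f(a)$ is a vanishing sphere of the pencil.
\end{lemma}

\begin{proof}
Near the critical point $q$, the thimble is the local stable manifold of the Hamiltonian vector field of $\operatorname{Im}(e^{i\vartheta}P)$, for a suitable $\vartheta$, and $q$ is a hyperbolic zero of this field \cite[Lemma 1.13]{Se}. Hyperbolic zeros and their local stable manifolds vary continuously, in the $C^1$ topology, under $C^1$-small changes of the field. Hence $f$ has a critical point near $q$, with a local thimble $C^1$-close to that of $P$. The rest of the thimble is obtained by parallel transport in a compact region without critical points, which is also stable. We may perturb $\vartheta$ and the path so as to avoid the other critical values of the pencil. We obtain a vanishing sphere whose preimage under $j_f$ is $C^1$-close to $a$. By Weinstein's neighborhood theorem this preimage is Lagrangian isotopic to $a$.
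\end{proof}

\section{Chains of vanishing spheres}\label{sec:chains}

The idea is to find a chain $a_1,a_2,a_3$ in $\Delta$ such that $\Gamma$ is generated by the stabilizers of its two ends.

\begin{proof}[Proof of Theorem \ref{thm:chain}]
Let
$$P(z)=z_1^2+\dots+z_{n-1}^2+q(z_n),\qquad q(w)=(w^2-1)(w^2-4).$$
Put $I_1=[-2,-1]$, $I_2=[-1,1]$, $I_3=[1,2]$, and consider the discs
$$D_i=\bigl\{(\sqrt{-q(w)}\,x,\,w):\ w\in I_i,\ x\in\R^{n-1},\ |x|\leq1\bigr\}.$$
Each $D_i$ is Lagrangian, contains one critical point of $P$, and is fibered by $P$ over a real segment. So it is a thimble. The boundaries $a_i\subset P^{-1}(0)$ form the usual $A_3$ chain (cf.\ \cite{KS}). Indeed, consecutive ones meet only at $(0,-1)$ or at $(0,1)$, with tangent spaces $\R^{n-1}$ and $i\R^{n-1}$.

Deform the given pair to $(P\sigma,\sigma)$ with a small error $\delta$. By Lemma \ref{lem:stable}, the images of $a_1,a_2,a_3$ under the embedding $j_f$ form a chain of vanishing spheres, which we denote by the same letters. Now deform the new pair to $(P\sigma,z_nP\sigma)$, again with error $\delta$. During this second deformation the first section remains close to $P\sigma$, so the embeddings $j_f$ carry the three spheres along. They are therefore vanishing spheres of the final pencil $(s^1,s^2)$, and it is enough to prove the theorem for this pencil.

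Its fiber $W_\lambda=Z(s^2-\lambda s^1)$, $\lambda\in\C$, is the zero set of a section that is $O(\delta)$-close in $C^1$ to
$$\frac{z_n-\lambda}{\sqrt{1+|\lambda|^2}}\,P\sigma ,$$
and the reference fiber is $W_\infty=Z(s^1)$. Let $U_+,U_-\subset\CP^1$ be open discs slightly larger than the hemispheres $\{\pm\operatorname{Re}\lambda\geq0\}\cup\{\infty\}$. For $\lambda\in U_+$ the first factor is bounded away from zero near $a_1$. So if $\delta$ was chosen small enough, every fiber over $U_+$ is, near $a_1$, the zero set of a function $C^1$-close to $P$. Thus $a_1$ extends to a continuous family of Lagrangian spheres in the fibers over the whole of $U_+$, and the monodromy of any loop of regular values in $U_+$ fixes the class of $a_1$. In the same way, the loops in $U_-$ fix the class of $a_3$. By van Kampen's theorem, loops of these two kinds generate the fundamental group of the set of regular values.

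Let $\cC\subset\Delta$ be the set of classes joined to $a_1$, or equivalently to $a_3$, by a chain in $\Delta$. The group $\Gamma$ preserves $\Delta$ and adjacency, and is generated by elements that fix a member of $\cC$. So it preserves $\cC$, and Theorem \ref{thm:AMP} gives $\cC=\Delta$.
\end{proof}

\section{Admissible curves on framed surfaces}\label{sec:surfaces}

From now on $\dim M=4$. Surfaces are compact, connected and oriented, and subsurfaces have nonempty boundary. Curves are simple and closed, and ``meeting once'' means meeting transversely in one point. Elements of $\Mod(S)$ are represented by diffeomorphisms equal to the identity near $\partial S$. We write $\zeta\in\pi_1(US)$ for the class of the fiber, which is central.

A \emph{framing} of $S$ is a section $\xi$ of $US$. It assigns to each oriented curve $c$ a winding number $\xi(c)\in\Z$. We have $\xi(\tau_b(c))=\xi(c)+\langle c,b\rangle\xi(b)$, and the winding numbers of the boundary components of a subsurface add up to its Euler characteristic \cite[Lemma 2.4]{CS2}. The stabilizer in $\Mod(S)$ of the homotopy class of $\xi$ relative to $\partial S$ is denoted $\Mod(S)[\xi]$. It contains the twists along all curves of winding number zero.

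\begin{theorem}[Theorem B(II) in \cite{CS2}]\label{thm:CS}
Let $(S,\xi)$ be a framed surface and let $c_1,\dots,c_l$ be curves of winding number zero. Suppose that there are subsurfaces $T_m\subset T_{m+1}\subset\dots\subset T_l=S$ such that:
\begin{enumerate}
\item The curves $c_1,\dots,c_m$ pairwise meet at most once, their intersection graph is a tree containing the $E_6$ diagram, and their regular neighborhood $T_m$ has genus at least $5$.
\item For $j>m$, $c_j\cap T_{j-1}$ is a single arc, and $T_j$ is obtained from $T_{j-1}$ by attaching a $1$-handle along the rest of $c_j$.
\end{enumerate}
Then the twists along $c_1,\dots,c_l$ generate $\Mod(S)[\xi]$.
\end{theorem}

We will produce curves by means of a standard device.

\begin{lemma}\label{lem:arc}
Let $(S,\xi)$ be a framed surface. Every one-holed torus in $S$ contains a nonseparating curve of winding number zero. If $T\subset S$ is a subsurface of genus at least $2$ and $\alpha\subset S$ is an embedded arc meeting $T$ exactly in its endpoints, then $\alpha$ can be closed up to a nonseparating curve of winding number zero by an arc in $T$ that does not separate $T$.
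\end{lemma}

\begin{proof}
For the first claim, take two curves meeting once and run the Euclidean algorithm on their winding numbers, twisting each along the other. For the second, take curves of winding number zero in two disjoint one-holed tori in $T$. Their band sum $b$ is nonseparating, and $\xi(b)=\pm1$ because the three curves bound a pair of pants. Close up $\alpha$ by an arc in $T$ meeting $b$ once, and apply the appropriate power of $\tau_b$. The resulting arc still meets $b$ once.
\end{proof}

Given a homomorphism $\pi_1(S)\to\pi$, we call a subsurface \emph{null} if its fundamental group maps trivially. The case of finite groups in the next lemma is an argument of Dunfield and Thurston \cite{DT}.

\begin{lemma}\label{lem:null}
Let $\pi$ be virtually polycyclic and $m\geq1$. There exists $m'$ such that, for every surface $S$ of genus $m'$ with connected boundary and every homomorphism $\pi_1(S)\to\pi$, there is a null subsurface of genus $m$ with connected boundary.
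\end{lemma}

\begin{proof}
The class of groups for which this holds for all $m$ is closed under extensions: apply the statement first to the quotient and then to the kernel. So we may assume that $\pi$ is infinite cyclic or finite. We may also assume that $m=1$, since disjoint null tori can be joined by a tree of bands.

If $\pi=\Z$, take $m'=2$. The homomorphism is a multiple of the intersection number with a nonseparating curve, and the complement of this curve contains a null one-holed torus.

Let $\pi$ have order $\nu$. Given nonseparating curves $b_1,\dots,b_\nu$ in disjoint one-holed tori, join them to a base point by disjoint arcs. Order and orient them so that each product $b_{i+1}\cdots b_j$ is represented by a curve, namely a band sum. Two of the $\nu+1$ products $b_1\cdots b_j$, $0\leq j\leq\nu$, have the same image in $\pi$, so one of these band sums lies in the kernel. In genus $\nu^2$ we therefore find $\nu$ disjoint one-holed tori, each containing curves $a_i,b_i$ meeting once, with $a_i$ in the kernel. Apply the same argument to these $b_i$, using arcs that avoid the $a_i$. We get a curve in the kernel which meets some $a_j$ once, and a neighborhood of the two is a null torus.
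\end{proof}

Now let $\rho:\pi_1(US)\to\Pi$ be a homomorphism with $\rho(\zeta)$ central, and put $\pi=\Pi/\langle\rho(\zeta)\rangle$. Call a curve \emph{$\rho$-admissible} if its tangent lift lies in $\ker\rho$. Null subsurfaces refer to the induced map $\pi_1(S)\to\pi$. We have two examples in mind. One is $\rho=\theta_*$, with $\pi=\pi_1(M)$. The other is the winding number $\pi_1(US)\to\Z$ of a framing, with $\pi=1$. The following proof uses a method of Putman \cite{Pu}.

\begin{proposition}\label{prop:conn}
For each virtually polycyclic group $\pi$ there is an integer $g_0(\pi)$ with the following property. Let $S$ have genus at least $g_0(\pi)$, and let $a,a'$ be $\rho$-admissible curves, each of them nonseparating in some null one-holed torus. Then $a$ and $a'$ are joined by a chain of $\rho$-admissible curves.
\end{proposition}

\begin{proof}
If $T$ is a null subsurface, then $\rho$ maps $\pi_1(UT)$ onto the cyclic group generated by $\rho(\zeta)$. Since $\pi_1(UT)$ is the product of a free group and $\langle\zeta\rangle$, this map lifts to a homomorphism to $\Z$ sending $\zeta$ to $1$. So $T$ has a framing whose curves of winding number zero are $\rho$-admissible.

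Suppose that $a_1,a_2$ are nonseparating curves in disjoint null subsurfaces $T_1,T_2$ with connected boundaries, whose genera add up to at least $4$. We claim that some $\rho$-admissible curve meets each of $a_1,a_2$ once. Join $T_1$ and $T_2$ by a band to get a null subsurface, and frame it as above. In it choose an arc $\alpha$ that crosses $a_1$, runs to $a_2$ and crosses $a_2$. The complement of a neighborhood of $a_1\cup\alpha\cup a_2$ is connected and has genus at least $2$, so Lemma \ref{lem:arc} proves the claim.

Let $m'$ be given by Lemma \ref{lem:null} for $m=3$, and put $g_0(\pi)=2m'+2$. Let $Y\subset\inte S$ be a subsurface of genus $m'$ with connected boundary. It contains null subsurfaces of genus $3$ with connected boundary, and these contain nonseparating $\rho$-admissible curves. There is another subsurface $Y'$ of the same kind disjoint from $Y$. By the claim, all the curves obtained in this way from $Y$ or from $Y'$ lie in one component of the graph of $\rho$-admissible curves. So $Y$ determines a component $\cC(Y)$, and disjoint subsurfaces determine the same one.

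The standard Dehn twist generators of $\Mod(S)$ \cite[\S4.4]{FM} are arranged along a row of handles. Taking two groups of $m'$ consecutive handles separated by a further handle, we find disjoint subsurfaces $Y_1,Y_2$ as above such that each generator $\tau$ fixes one of them. For $f\in\Mod(S)$ we have $\cC(fY_1)=\cC(fY_2)$, and hence $\cC(f\tau^{\pm1}Y_1)=\cC(fY_1)$. As $\Mod(S)$ acts transitively on the subsurfaces $Y$, the component $\cC(Y)$ does not depend on $Y$. Finally, any one-holed torus is disjoint from some $Y$, so the claim shows that $a$ and $a'$ lie in this component.
\end{proof}

We now return to the fiber $W$.

\begin{definition}
A framed subsurface $(S,\xi)$ of $W$ is full if every curve that is nonseparating in $S$ and has winding number zero belongs to $\Delta$.
\end{definition}

Fullness is inherited by subsurfaces. Fix $h=\max\{13,g_0(1)\}$. We say that a subsurface $S$ is \emph{glued} from subsurfaces $S_1$ and $S_2$ if $S=S_1\cup S_2$, the intersection $S_0=S_1\cap S_2$ is a connected subsurface of genus at least $h$, and the closures of $S_1-S_0$ and $S_2-S_0$ are disjoint and consist of surfaces attached to $S_0$ along arcs of $\partial S_0$.

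\begin{proposition}\label{prop:glue}
If $S$ is glued from $S_1$ and $S_2$, and $\xi$ is a framing of $S$ for which $S_1$ and $S_2$ are full, then $(S,\xi)$ is full.
\end{proposition}

\begin{proof}
We first construct curves $c_1,\dots,c_{11}\subset\inte S_0$ of winding number zero such that $c_i$ meets $c_{i+1}$ once for $i\leq9$, $c_{11}$ meets $c_3$ once, and there are no other intersections. Let $c_1$ be any nonseparating curve of winding number zero. Each further curve is given by Lemma \ref{lem:arc}, where $T$ is the complement in $S_0$ of a neighborhood of the previous curves, and $\alpha$ is a short arc crossing one of them. At each step $T$ remains connected and its genus drops by at most one, so the construction can be completed. The neighborhood $T_{11}$ of these curves satisfies condition (i) of Theorem \ref{thm:CS}.

The complement of $T_{11}$ in $S_0$ is connected and contains $\partial S_0$. So, up to isotopy, $S_0$ is obtained from $T_{11}$ by attaching $1$-handles. Likewise $S_1$ and $S_2$ are obtained from $S_0$ by attaching $1$-handles. Attach first the handles of $S_0$, then those of $S_1$, and then those of $S_2$. By Lemma \ref{lem:arc}, the core of a handle of $S_i$ can be closed up, in the part of $S_i$ already built, to a nonseparating curve of winding number zero.

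All the curves obtained belong to $\Delta$, because $S_1$ and $S_2$ are full. By Theorem \ref{thm:CS}, $\Gamma$ contains $\tau_d$ for every curve $d\subset S$ with $\xi(d)=0$. If such a curve meets some $c\in\Delta$ once, then $d=\tau_c\tau_d(c)\in\Delta$. Since by Proposition \ref{prop:conn} every nonseparating curve of winding number zero is joined to $c_1$ by a chain of such curves, $(S,\xi)$ is full.
\end{proof}

\section{Topology of the fiber at bounded scale}\label{sec:local}

For large $k$, the balls of $M$ of a given radius are contractible. Over such a ball $E$ has a section, unique up to homotopy. So a subset of $W$ of bounded diameter has a \emph{local framing}, well defined up to homotopy and compatible with restriction. Similarly, a loop in $W$ of bounded diameter has a \emph{local lift} to $UW$, characterized up to homotopy by being contractible in the restriction of $E$ to a ball of bounded radius. Within a given ball, local lifts are compatible with products and with homotopies in $W$.

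We will use the following result.

\begin{theorem}[Theorem B in \cite{PS}]\label{thm:PS}
Consider an isolated plane curve singularity, not of type $A$ or $D$, whose Milnor fiber has genus at least $5$. A nonseparating curve in the Milnor fiber is a vanishing cycle of the singularity if and only if it has winding number zero with respect to the Hamiltonian vector field of the defining function.
\end{theorem}

Recall that the vanishing cycles of a singularity are the images of the members of a distinguished basis, for any morsification, under the group generated by the twists along that basis \cite[Chapters 2 and 3]{AGV}.

\begin{proposition}\label{prop:local}
For every $R>0$ there exists $R'$ such that, for all large $k$ and all $p\in M$, there is a subsurface $S\subset W$ of genus at least $h$ which is full for its local framing and satisfies
$$W\cap B(p,R)\subset S\subset B(p,R').$$
\end{proposition}

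\begin{proof}
If this fails, there are $k_j\to\infty$ and points $p_j$ for which no such $S$ exists with $R'=j$. Work in Darboux coordinates at $p_j$. On each ball of $\C^2$ the functions $s^1/\sigma$ are bounded in $C^3$, and their antiholomorphic derivatives tend to zero. Passing to a subsequence, they converge in $C^2$ on compact sets to an entire function $F$. (Limits of this kind are studied in \cite{Mo}.) We will construct $S$ for all large $j$ with a fixed $R'$, which is a contradiction.

Since $s^1$ is $\e$-transverse and $C^2$-bounded, the implicit function theorem gives $\eta>0$ with the following property. If a section is $\eta$-close to $s^1$ in $C^1$ on the unit neighborhood of a set, then near that set its zero locus is a normal graph over $W$, of height less than $1/2$.

Choose a polynomial $P$ with $|(P-F)\sigma|_{C^1}<\eta/3$ on $B(R+3)$. After adding a small generic polynomial of high degree, we may assume that $P$ has nondegenerate critical points with distinct nonzero critical values, that its homogeneous part $P_d$ of top degree has no multiple factors, and that $(d-1)(d-2)/2\geq h$. Then $t^dP(z/t)$, for small $t$, is a morsification of the isolated singularity $P_d$, which is not of type $A$ or $D$. So for large $R_1$ the surface $C=P^{-1}(0)\cap B(R_1)$ is a Milnor fiber of $P_d$, of genus $(d-1)(d-2)/2$. Since $|dP|\to\infty$ at infinity, the thimbles of $P$ are defined and compact. Fix a distinguished basis, and choose $R_1>R+3$ and $\delta_1>0$ so that Lemma \ref{lem:stable} applies to all its members. We take $\delta_1$ so small that $f^{-1}(0)\cap B(R_1)$ is a $C^1$-small deformation of $C$ whenever $|f-P|_{C^2}<\delta_1$ on $B(R_1+1)$.

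Next let $Q$ be a Taylor polynomial of $P-F$ such that
$$|F+Q-P|_{C^2}<\delta_1/2\ \text{ on }B(R_1+1),\qquad |Q\sigma|_{C^1}<\eta/2\ \text{ on }B(R+3).$$
Choose $R_2>R_1+1$ such that $|Q\sigma|_{C^1}<\eta/2$ outside $B(R_2)$. Finally, deform the pair $(s^1,s^2)$ to $(s^1+Q\sigma,\sigma)$ with a sufficiently small error, and write $W_t=Z(s^1_t)$.

For large $j$, the final pencil is $\delta_1$-close to $P$ in $C^2$ on $B(R_1+1)$. So $C'=W_1\cap B(R_1)$ is a copy of $C$ in which the distinguished basis consists of vanishing cycles of this pencil. Hence all the vanishing cycles of the singularity are vanishing cycles of the pencil. The Hamiltonian field of $P$ is dual to $dP$ under $dz_1\wedge dz_2$. The adjunction isomorphism therefore sends it to a constant multiple of $(\partial_{z_1}\wedge\partial_{z_2})\ox\sigma^{-1}$, which means that it gives the local framing. By Theorem \ref{thm:PS}, $C'$ is full for the local framing.

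Throughout the deformation, $s^1_t$ is $\eta$-close to $s^1$ on $B(R+3)$ and outside $B(R_2)$. So we can trivialize the family by diffeomorphisms $\psi_t:W\to W_t$ which are given by the normal graphs on $B(R+1)$ and outside $B(R_2+2)$. Put $S=\psi_1^{-1}(C')$. Then $W\cap B(R+1)\subset S$, and $\psi_t(S)\subset B(R_2+3)$ for all $t$. The last inclusion implies that $\psi_1$ matches the local framings of $S$ and $C'$. As $\psi_1$ also matches the vanishing cycles, $S$ is full. On fixed balls the metrics $g_k$ converge to the Euclidean one, so $R'=R_2+4$ works for all large $j$.
\end{proof}

Let $R_0$ be the value of $R'$ for $R=1$. Note two consequences of the proposition. Every point of $M$ is within distance $R_0$ of $W$. Also, two points of $W$ at bounded distance in $M$ are joined in $W$ by a path of bounded diameter.

\begin{lemma}\label{lem:kernel}
For large $k$, the kernel of $\theta_*:\pi_1(UW)\to\pi_1(E)$ is normally generated by the local lifts of loops whose diameter is at most a constant independent of $k$.
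\end{lemma}

\begin{proof}
Triangulate $M$ by simplices of diameter at most $1$, with $W$ as a subcomplex. Let $K$ be the union of $W$ and the $1$-skeleton. By the two consequences just noted, applied to vertices and to edges respectively, there is a retraction $q:K\to W$ that moves points a bounded distance. It is homotopic to the inclusion along short geodesics, and parallel transport along them lifts $q$ to a retraction $\tilde q:E|_K\to E|_W=UW$.

The kernel of $\pi_1(E|_K)\to\pi_1(E)$ is normally generated by the boundaries of sections of $E$ over the $2$-simplices. Their images under $\tilde q$ are contractible in $E$ over balls of bounded radius, so they are local lifts. Write an element of $\ker\theta_*$ as a product of conjugates of these boundaries in $\pi_1(E|_K)$, and apply $\tilde q$.
\end{proof}

To use Proposition \ref{prop:glue} we need full subsurfaces whose intersections are connected. Suppose we are given disjoint subsurfaces $V_v\subset W$, called \emph{blocks}, and disjoint bands attached to them. They define a graph $G$, possibly with loops and multiple edges. For a connected subgraph $A\subset G$, let $S_A$ be the union of its blocks and bands.

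\begin{proposition}\label{prop:cover}
For large $k$ there exist such a system of blocks and bands, and a family $\cF$ of connected subgraphs of $G$, with the following properties.
\begin{enumerate}
\item Every block has genus at least $h$, and $W-S_G$ is a union of discs.
\item Every vertex of $G$ is a member of $\cF$, and every edge lies in a member of $\cF$. The intersection of two members of $\cF$ is empty or connected.
\item The subsurfaces $S_A$, $A\in\cF$, have bounded diameter and are full for their local framings $\xi_A$.
\item The local lifts of the loops in the $S_A$, $A\in\cF$, normally generate $\ker\theta_*$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a maximal $3R_0$-separated set $\{p_v\}$ in $M$. A ball of bounded radius contains a bounded number of these points. Choose subsurfaces $Y_v\subset W\cap B(p_v,R_0)$ of genus at least $h$; they are disjoint. Triangulate $W$ by simplices of diameter at most $1$, so that the $Y_v$ are subcomplexes. By Proposition \ref{prop:local}, the vertices lying in the closed ball $B(p_v,3R_0)$ are contained in a connected subgraph $C_v$ of the $1$-skeleton, of bounded diameter. Color the indices $v$ with a bounded number of colors, so that graphs $C_v$ of the same color are disjoint.

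We now grow trees from the $Y_v$. At the start, the vertices of $\bigcup Y_v$ are declared used. For each color in turn, and each $v$ of that color, we repeatedly add an edge of $C_v$ joining a used vertex to an unused one, until all the vertices of $C_v$ are used. The diameter of each component grows by a bounded amount for each color. In the end we have disjoint complexes of bounded diameter which contain all the vertices, each consisting of one $Y_v$ with trees attached. Their regular neighborhoods are the blocks, and the remaining edges give the bands. This proves (i).

Give the edges of $G$ lengths in $[1,2]$ that are linearly independent over $\mathbb Q$. Then any two vertices are joined by a unique shortest path. Call a subgraph \emph{convex} if it contains the shortest path between any two of its vertices. Let $\cF$ be the family of nonempty convex subgraphs of total length at most $\ell$, where $\ell\geq4$ is a constant to be chosen. Intersections of convex subgraphs are convex, and the union of an edge with the shortest path between its ends is convex. This gives (ii). For fixed $\ell$ and large $k$, (iii) follows from Proposition \ref{prop:local}.

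It remains to prove (iv). After a small homotopy, a path in $W$ with ends in the blocks is made of paths in blocks and crossings of bands. We define its length to be that of the corresponding walk in $G$. Two blocks at bounded distance in $M$ are joined by such a path of bounded diameter. This path meets a bounded number of different blocks, so the two blocks are at bounded distance in $G$. Consequently each of the loops in Lemma \ref{lem:kernel} stays within a bounded distance $\ell_0$ in $G$ of its initial vertex. Inserting shortest paths to the base point, we write it as a product of loops of length at most $2\ell_0+2$. Take $\ell=2\ell_0+4$.

Now let $\gamma$ be a loop of length at most $\ell$, and let $A$ be the subgraph that it traverses. If $A$ is convex, then $A\in\cF$. Otherwise there are two vertices of $A$ whose shortest path does not lie in $A$. Split $\gamma$ at these vertices, so that it is conjugate to $\gamma_1\gamma_2$, and let $\beta$ be a path with the same ends as $\gamma_1$ that follows the shortest path. Then $\beta$ is strictly shorter than $\gamma_1$ and $\gamma_2$, so $\gamma_1\beta^{-1}$ and $\beta\gamma_2$ are strictly shorter than $\gamma$. Only finitely many lengths occur, and each such step takes place in a ball of bounded radius. By induction on the length, the local lift of $\gamma$ is a product of conjugates of local lifts of loops in the $S_A$, $A\in\cF$.
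\end{proof}

\section{Characterization of the vanishing cycles}\label{sec:proofs}

Fix a large $k$ and the data of Proposition \ref{prop:cover}. We consider automorphisms of the principal circle bundle $UW$ that cover orientation-preserving diffeomorphisms of $W$, up to isotopy. They need not be derivatives of diffeomorphisms. They act on isotopy classes of framed subsurfaces, a framing being a section of $UW$.

For $A\in\cF$ and $f\in\Mod(S_A)$, let $\hat f$ be the automorphism covering $f$ which preserves the section $\xi_A$ over $S_A$ and is the identity elsewhere. Its isotopy class depends only on $f$ and the homotopy class of $\xi_A$. Let $N$ be the group generated by all the $\hat f$. We stress that $f$ is an arbitrary element of $\Mod(S_A)$, so in general it does not belong to $\Gamma$.

\begin{proposition}\label{prop:N}
The image of $(S_A,\xi_A)$, $A\in\cF$, under any element of $N$ is full.
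\end{proposition}

\begin{proof}
Let $\cK$ be the smallest class of framed subsurfaces that contains all the $(S_A,\xi_A)$, $A\in\cF$, and is closed under the following operations: isotopy of the subsurface and homotopy of the framing; restriction to a subsurface; and passing from $(S_1,\xi)$ and $(S_2,\xi)$ to $(S,\xi)$ when $S$ is glued from $S_1$ and $S_2$. By Proposition \ref{prop:glue}, every member of $\cK$ is full. So it suffices to show that $N$ preserves $\cK$.

The three operations commute with all bundle automorphisms. Thus we need only check that $\hat f(S_{A'},\xi_{A'})\in\cK$ for $A,A'\in\cF$ and $f\in\Mod(S_A)$. This is clear if $A$ and $A'$ are disjoint. Otherwise $S_A\cap S_{A'}=S_{A\cap A'}$ is connected and has genus at least $h$. Then $S_A\cup S_{A'}$, with its local framing, belongs to $\cK$. This framed subsurface is preserved by $\hat f$, so $\hat f(S_{A'},\xi_{A'})$ is obtained from it by restriction.
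\end{proof}

Next we show that $N$ contains many disc-pushing maps. Pushing maps of subsurfaces play a similar part in \cite{Sa} and \cite{CS2}. Fix a block $V$, with local framing $\xi$, and a one-holed torus $X\subset\inte V$. Choose curves $c,d_0\subset X$ meeting once, with $\xi(c)=0$. Thus $c\in\Delta$. Put $Z=W-\inte X$ and $Z_A=S_A\cap Z$, and fix a base point $*\in\partial Z$.

Cut $W$ along $c$ and cap one of the two boundary circles with a disc $D$. The resulting surface $Y$ is the union of $Z$ and an annulus. Extend the bundle $UW$ to a circle bundle $U'\to Y$ in such a way that $\xi$ extends over $D$. Then $\pi_1(U')=\pi_1(UZ)$.

Let $\mathcal E$ be the space of bundle maps $U'|_D\to U'$ covering orientation-preserving embeddings $D\to\inte Y$, based at the inclusion. It is homotopy equivalent to the fiber product $UY\times_YU'$. A loop $\gamma$ in $\mathcal E$ extends to an isotopy of bundle automorphisms of $U'$, fixed near $\partial Y$. The final automorphism is the identity over $D$, so it defines an automorphism $\Push(\gamma)$ of $UW$. As in the Birman exact sequence \cite[\S4.2]{FM}, $\Push$ is a homomorphism on $\pi_1(\mathcal E)$, up to the order of composition.

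Following a point over $D$ gives a surjection $\operatorname{tr}:\pi_1(\mathcal E)\to\pi_1(U')=\pi_1(UZ)$. Its kernel is generated by the rotation of $D$, lifted so as to preserve $\xi$. The push of this rotation is $\hat\tau_c^{\pm1}\in N$. So there is a subgroup $H\subset\pi_1(UZ)$ such that
$$\Push(\gamma)\in N\iff\operatorname{tr}(\gamma)\in H.$$
It has the following two properties.
\begin{enumerate}
\item[(a)] $H$ contains the local lifts of the loops in $V\cap Z$. Indeed, if $D$ is dragged along such a loop by maps that preserve $\xi$, the push is $\hat f$ for some $f\in\Mod(V)$.
\item[(b)] $H$ is invariant under $\hat f$, for all $A\in\cF$ and $f\in\Mod(Z_A)$. Indeed, $\hat f$ belongs to $N$ and is the identity over $X$, and $\hat f\Push(\gamma)\hat f^{-1}=\Push(\hat f\circ\gamma)$.
\end{enumerate}

\begin{proposition}\label{prop:H}
$H$ contains the kernel of $\pi_1(UZ)\to\pi_1(E)$.
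\end{proposition}

\begin{proof}
Let $H'\subset\pi_1(UZ)$ be the normal closure of the local lifts of the loops in the $Z_A$, $A\in\cF$. It contains the local lift of $\partial X$. By van Kampen's theorem, the projection onto $\pi_1(UZ)/H'$ extends to a homomorphism on $\pi_1(UW)$ that kills the local lifts of the loops in $X$. This homomorphism kills the local lifts of the loops in every $S_A$, and hence it kills $\ker\theta_*$, by Proposition \ref{prop:cover}(iv). So the kernel in the statement lies in $H'$, and it remains to prove that $H'\subset H$.

Let $\alpha$ be a path in $Z_G$ starting at $*$, made of paths in blocks and $m$ crossings of bands, and ending in a block of $A\in\cF$. Let $\tilde\alpha$ be a lift of $\alpha$ to $UZ$ starting at the base point. For a loop $\beta$ in $Z_A$ based at $\alpha(1)$, let $\tilde\beta$ be its local lift based at $\tilde\alpha(1)$. Put
$$Q(\alpha,A)=\{\beta\in\pi_1(Z_A,\alpha(1)):\ \tilde\alpha\tilde\beta\tilde\alpha^{-1}\in H\}.$$
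This is a subgroup, and it does not depend on $\tilde\alpha$ because $\zeta$ is central. Since $Z-Z_G$ is a union of discs, the elements $\tilde\alpha\tilde\beta\tilde\alpha^{-1}$ generate $H'$. We prove by induction on $m$, for all $A$ simultaneously, that $Q(\alpha,A)$ is the whole of $\pi_1(Z_A,\alpha(1))$. This assertion is not affected by removing from $\alpha$ a final portion contained in $Z_A$.

If $m=0$, we may take $\alpha$ constant, and by (a) the group $Q(\alpha,A)$ contains the loops in $V\cap Z$. If $m>0$, let $e$ be the last band crossed. When $e$ belongs to $A$, we remove this crossing and conclude by induction. When it does not, we may assume that $\alpha$ ends at the point where it leaves $e$. The previous case, applied to a member of $\cF$ containing $e$, then shows that $Q(\alpha,A)$ contains the loops of $Z_A$ lying in the last block. So in all the cases that remain, $\alpha(1)\in\partial Z_A$ and $Q(\alpha,A)$ contains a nonseparating simple loop.

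We claim that $Q(\alpha,A)$ is invariant under every $f\in\Mod(Z_A)$. The path $\hat f(\tilde\alpha)$ differs from $\tilde\alpha$ only over the maximal subpaths of $\alpha$ in $Z_A$. Such a subpath $\mu$ has its ends on $\partial Z_A$. As $\hat f$ preserves $\xi_A$, its effect there is, up to homotopy, to insert the local lift of the loop $f(\mu)\mu^{-1}$ at the beginning of $\mu$. Each nonconstant $\mu$ begins after fewer than $m$ crossings. By induction, $\hat f(\tilde\alpha)\simeq x\tilde\alpha$ for some $x\in H$. If now $\beta\in Q(\alpha,A)$, property (b) gives
$$x\,\tilde\alpha\,\widetilde{f(\beta)}\,\tilde\alpha^{-1}x^{-1}=\hat f(\tilde\alpha\tilde\beta\tilde\alpha^{-1})\in H,$$
so $f(\beta)\in Q(\alpha,A)$. This proves the claim.

By the classification of surfaces, the nonseparating simple loops in $Z_A$ based at a boundary point form a single $\Mod(Z_A)$-orbit, up to inversion. They generate the fundamental group, because $Z_A$ has positive genus. This completes the induction.
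\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The map $\theta$ is defined for every regular fiber of the pencil once a defining section is chosen, and it varies continuously along a path of regular values. After a loop the defining section returns to itself up to a scalar, which does not change the homotopy class of $\theta$. Hence $\Gamma$ preserves admissibility. The curve $c\in\Delta$ chosen above is admissible, so by Theorem \ref{thm:AMP} all vanishing cycles are. By Theorem \ref{thm:chain} they lie in one component of the graph of admissible curves.

To see that they fill this component, we must show that an admissible curve $d$ meeting a vanishing cycle once belongs to $\Delta$. By Theorem \ref{thm:AMP} we may assume that this vanishing cycle is $c$. After an isotopy, $d$ agrees with $d_0$ near $c$. In $Y$, the curves $d_0$ and $d$ become embedded arcs from $\partial Y$ to $\partial D$. Drag $D$ along $d_0$ until it is close to $\partial Y$, and then back along $d$. This gives an isotopy of $Y$ whose final map is the identity on $D$ and takes $d_0$ to $d$. Lift the motion of $D$ to a loop $\gamma$ in $\mathcal E$.

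The automorphism $\Push(\gamma)$ takes the section $\xi|_{d_0}$ to a section $\tilde d$ of $UW$ over $d$. Composing $\gamma$ with a full rotation of the fibers changes the homotopy class of $\tilde d$ by one turn. So we can choose $\gamma$ in such a way that $\tilde d$ is homotopic to the tangent field of $d$.

The map $\theta$ extends to a map $\theta':U'\to E$: send $D$ to a disc bounded by $c$ in a ball containing $V$, and use the section of $E$ over that ball. The isotopy which defines $\Push(\gamma)$ moves the arc $\xi|_{d_0}$ to the arc $\tilde d$, keeping one end fixed, while the other end traces $\operatorname{tr}(\gamma)$. Therefore
$$\theta(\tilde d)\simeq\theta(\xi|_{d_0})\cdot\theta'(\operatorname{tr}\gamma)$$
as loops in $E$. The loop $\theta(\xi|_{d_0})$ is contractible because $\xi$ is the local framing, and $\theta(\tilde d)$ is contractible because $d$ is admissible. By Proposition \ref{prop:H} we get $\operatorname{tr}(\gamma)\in H$, that is, $\Push(\gamma)\in N$.

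By Proposition \ref{prop:N}, the image of $(V,\xi)$ under $\Push(\gamma)$ is full. It contains $c$ and $d$, so $d$ is nonseparating in it. Its framing restricts to $\tilde d$ over $d$, so $d$ has winding number zero. Thus $d\in\Delta$.

Finally, each ball $B(p,R_0)$ contains a subsurface of genus at least $h$. By Lemma \ref{lem:arc} it contains two curves meeting once, of winding number zero for the local framing, and these are admissible. Conversely, let $a,a'\subset B(p,R_0)$ be admissible curves meeting once. By Proposition \ref{prop:local} they lie in a full subsurface of genus at least $h$, and $a$ is nonseparating in it. Lemma \ref{lem:arc} gives a vanishing cycle meeting $a$ once. So $a$, and likewise $a'$, belongs to $\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poly}]
Let $c$ be a vanishing cycle. It is admissible, and by Theorem \ref{thm:main} it meets another vanishing cycle once. A neighborhood $X$ of the two is a one-holed torus whose fundamental group maps trivially to $\pi_1(M)$. Since $\pi_1(W)\to\pi_1(M)$ is surjective by the Lefschetz hyperplane theorem \cite{Do96}, so is $\pi_1(W-X)\to\pi_1(M)$. This gives (ii).

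Conversely, let $c$ satisfy (i) and (ii), and choose a curve $d_0$ meeting it once. Form the surface $Y\supset D$ by cutting along $c$ as before. The map to $M$ extends over $D$, because $c$ is contractible in $M$. Dragging $D$ along a loop in $Y$ turns $d_0$ into another curve meeting $c$ once, and multiplies its class in $\pi_1(M)$ by the class of the loop. By (ii), we obtain in this way a curve that is contractible in $M$. So $c$ is nonseparating in a null one-holed torus, as is every vanishing cycle. By the adjunction formula the genus of $W$ exceeds $g_0(\pi_1(M))$ for large $k$. Proposition \ref{prop:conn}, applied to $\rho=\theta_*$, joins $c$ to a vanishing cycle by a chain of admissible curves. By Theorem \ref{thm:main}, $c\in\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spin}]
By Theorem \ref{thm:poly}, $\Gamma$ is generated by the twists along all the nonseparating curves on whose tangent lifts the $r$-spin structure $\theta_*$ vanishes. Calderon and Salter \cite{CS1} proved that, on a closed surface of genus at least $5$, these twists generate the stabilizer of the $r$-spin structure. (For $r=1$ this is the Dehn--Lickorish theorem.) For large $k$ we have $r\neq0$, so there are finitely many $r$-spin structures and the index is finite.
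\end{proof}

\section{Towards the monodromy of every symplectic $4$-manifold}\label{sec:final}

A question of Baykur, recorded in \cite{BS2}, asks which symplectic $4$-manifolds carry a Lefschetz pencil whose monodromy is the whole mapping class group of the fiber. Holomorphic pencils are treated in \cite{BS2}. In the symplectic case we obtain

\begin{corollary}
Let $M$ be a closed simply connected symplectic $4$-manifold with $b_2(M)\geq2$ and $c_1(M)\neq0$. After an arbitrarily small deformation of the symplectic form, $M$ has symplectic Lefschetz pencils of arbitrarily large genus with $\Gamma=\Mod(W)$.
\end{corollary}

\begin{proof}
Deform $\omega$ so that $[\omega]/2\pi$ is rational and not proportional to $c_1(M)$, and rescale it so that this class is a primitive integral class $l$. Write $c_1(M)=al+bl'$, where $l,l'$ are part of a basis of $H^2(M;\Z)$. Then $b\neq0$ and $r=\gcd(a-k,b)$, which equals $1$ for infinitely many $k$. Apply Theorem \ref{thm:spin}.
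\end{proof}

For a general fundamental group, Theorem \ref{thm:main} determines $\Delta$, and hence $\Gamma$, but only by means of a graph. Conditions (i) and (ii) of Theorem \ref{thm:poly} are necessary for every $M$. Our proof of their sufficiency depends on Lemma \ref{lem:null}, which is false for groups containing a nonabelian free subgroup. We leave open the following

\begin{question}
Does Theorem \ref{thm:poly} hold without any hypothesis on $\pi_1(M)$?
\end{question}

\end{document}
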